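# Sverdrup balance and western boundary currents for the nonlinear Boussinesq equations over general topography

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the wind-driven ocean circulation from the nonlinear three-dimensional rotating Boussinesq equations in a closed basin. The basin may have seamounts, saddles, plateaus and vertical cliffs. The results hold for all Leray solutions, with ill-prepared data, no density diffusion and arbitrarily small aspect ratio. We first prove a quantitative quasi-geostrophic approximation in every bounded Lipschitz domain. We then let the Rossby number tend to 0 and $\beta$ to infinity simultaneously. At every Reynolds number, the Sverdrup relation holds and a western boundary current forms. Below a threshold independent of the small parameters, we identify the whole limit: the Sverdrup flow with Godfrey's island rule at each depth, Munk layers on the western slopes, and jets that separate from the topography.

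## 1. Introduction

### 1.1 The model

Let $x_1,x_2,x_3$ point east, north and up. Write $u=(u_h,u_3)$, $v^\perp=(-v_2,v_1)$, $\nabla_h^\perp=(-\partial_2,\partial_1)$ and $\operatorname{curl}v=\partial_1v_2-\partial_2v_1$. In a bounded connected Lipschitz domain $\Omega\subset\mathbb R^3$, consider

$$
\begin{aligned}
&(\partial_t+u\cdot\nabla-\Delta_\nu)u_h+\varepsilon^{-1}(1+\varepsilon\beta x_2)u_h^\perp+\varepsilon^{-1}\nabla_hp=\beta f,\\
&\delta^2(\partial_t+u\cdot\nabla-\Delta_\nu)u_3+\varepsilon^{-1}(\partial_3p+\rho)=0,\\
&(\partial_t+u\cdot\nabla)\rho=\varepsilon^{-1}u_3,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0 .
\end{aligned}\tag{1.1}
$$

Here $\Delta_\nu=\nu_h\Delta_h+\nu_3\partial_3^2$, $0<\varepsilon\le1$ and $0<\delta\le\frac12$. The viscosities $\nu_h,\nu_3>0$ and the final time $T$ are fixed, and $\nu=\min(\nu_h,\nu_3)$. Thus time is measured in viscous units, and the size of $f/\nu$ is the Reynolds number. This is the system of Dalibard and Gentil [1] with the advection terms restored.

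Put $Q=(0,T)\times\Omega$. Let $\|\cdot\|$ and $\|\cdot\|_Q$ be the $L^2$ norms on $\Omega$ and $Q$. Set

$$
E=\tfrac12\big(\|u_h\|^2+\delta^2\|u_3\|^2+\|\rho\|^2\big),\qquad a(v,w)=\int_\Omega\nu_h\nabla_hv:\nabla_hw+\nu_3\,\partial_3v\cdot\partial_3w .
$$

A *Leray solution* is a weak solution with $(u,\rho)\in C_w([0,T];L^2)$ and $u\in L^2(0,T;H_0^1)$ that satisfies

$$
E(t)+\int_0^t\big(a(u_h,u_h)+\delta^2a(u_3,u_3)\big)\le E(0)+\beta\int_0^t\!\!\int_\Omega f\cdot u_h .\tag{1.2}
$$

Test functions are smooth on $\overline Q$. Those for the momentum equations are divergence free and vanish on $\partial\Omega$. The usual regularization argument gives such solutions for all finite-energy data.

### 1.2 Previous results

*Two dimensions.* Desjardins and Grenier [2] justified the Sverdrup flow and Munk layers for a nonlinear homogeneous model. They assume a small wind, a basin $\{x_W(x_2)<x_1<x_E(x_2)\}$, and forcing that vanishes near the northern and southern coasts. The stationary Munk equation was studied in [3], and with islands in [4]. Dalibard and Saint-Raymond [5] treated degenerate coasts and separated zonal layers for the linear stationary equation.

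*Three dimensions.* Quasi-geostrophic limits are known in the whole space and between flat plates [6–9]. In cylinders there is a formal derivation [10]. Budahazy and Liu [11] recently obtained the planetary geostrophic limit on the torus. Large topography is treated in [12], for an unstratified fluid with well-prepared data, parallel isobaths and no $\beta$-effect.

Dalibard and Gentil [1] combine stratification, slope and $\beta$-effect. They construct expansions to all orders for the linearized system in a tilted half-space. They name nonlinearity and arbitrary topography as the two most important extensions, and note that no general method exists for critical points and cliffs. We treat both extensions together.

### 1.3 The quasi-geostrophic approximation

Call a function $\Phi$, smooth up to the boundary, *admissible* if $\nabla_h\Phi=0$ on $\partial\Omega$. For horizontal fields $v,w$ and a scalar $\sigma$, define

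$$
Y_\Phi(v,\sigma)=\int_\Omega v\cdot\nabla_h^\perp\Phi-\sigma\,\partial_3\Phi,\qquad
\mathcal N_\Phi(v,w)=\sum_{i=1}^3\int_\Omega\partial_i\Phi\;v\cdot\partial_iw^\perp,
$$

$$
\mathcal R_\Phi(v)=\beta\int_\Omega\big(f\cdot\nabla_h^\perp\Phi+\Phi v_2\big)-a(v,\nabla_h^\perp\Phi)+\mathcal N_\Phi(v,v).
$$

Let $\|\cdot\|_*$ be the dual norm of $H^1(\Omega)$. The failure of geostrophic balance is measured by

$$
\mathcal D(v,\sigma)=\|\operatorname{div}_hv\|_*+\|\nabla_h\sigma-\partial_3v^\perp\|_{H^{-4}(\Omega)} .
$$

**Theorem 1.** *There are absolute constants $\theta>0$ and $N\ge1$ with the following property. Let $\Omega$ be any bounded connected Lipschitz domain, and let $\Lambda\ge1$ bound $|\beta|$, $E(0)^{1/2}$ and $\|\beta f\|_Q$. Every Leray solution satisfies*

$$
\big\|\,\|u_3\|_*+\mathcal D(u_h,\rho)\,\big\|_{L^2(0,T)}\le C\Lambda^N\varepsilon^\theta ,\tag{1.3}
$$

*and, for every admissible $\Phi$ and every $t\le T$,*

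$$
\Big|\,\big[Y_\Phi(u_h,\rho)\big]_0^t-\int_0^t\big(Y_{\partial_t\Phi}(u_h,\rho)+\mathcal R_\Phi(u_h)\big)\Big|\le C\Lambda^N\varepsilon^\theta\|\Phi\|_{C^N}.\tag{1.4}
$$

*The constant $C$ depends only on $\Omega,\nu_h,\nu_3,T$.*

*Suppose that $\beta,f$ are fixed, $E(0)$ is bounded and $\varepsilon\to0$. Then along a subsequence $u_h$ converges strongly in $L^2(Q)$ and $\rho$ converges weakly. The limit has $\mathcal D=0$ and satisfies (1.4) with zero right side, in the sense of distributions in time.*

Locally the limit has the form $(\nabla_h^\perp p,-\partial_3p)$, where

$$
(\partial_t+\nabla_h^\perp p\cdot\nabla_h)\Delta p+\beta\partial_1p-\Delta_\nu\Delta_hp=\beta\operatorname{curl}f,\qquad\nabla_hp|_{\partial\Omega}=0 .
$$

The convergence of the velocity is strong even for ill-prepared data.

### 1.4 Basins and the Sverdrup flow

Let $n$ be the **inward** unit normal. A *basin* is a bounded connected Lipschitz domain with the following properties.

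- **(B1)** $\partial\Omega$ has a finite triangulation by smoothly embedded closed triangles, called faces.
- **(B2)** For some $M$, almost every horizontal section of $\partial\Omega$ has at most $M$ components.
- **(B3)** $\partial\Omega$ contains either an open piece of a non-horizontal plane, or a closed horizontal curve near which $\partial\Omega$ is smooth and $0<|n_3|<1$.

Every Lipschitz polyhedron is a basin. So is every smooth domain on whose boundary $x_3$ has finitely many critical values: for (B3), take a regular level just above the lowest one. The critical points may be arbitrarily degenerate.

Split the open faces into

$$
\Gamma_W=\{n_1>0\},\quad\Gamma_E=\{n_1<0\},\quad\Gamma_N=\{n_1=0\ne n_2\},\quad\Gamma_H=\{n_h=0\}.
$$

A level $z$ is *regular* if the plane $x_3=z$ misses the vertices and is transversal to all faces and edges. By Sard's theorem, the regular levels form an open set of full measure. At a regular level, the section $\Omega_z$ is bounded by at most $M$ disjoint piecewise smooth Jordan curves. We call them *contours*. They vary smoothly with $z$.

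Let $f$ be smooth on $[0,T]\times\mathbb R^3$. At each time and regular level, define the *Sverdrup stream function* $\psi$ on $\mathbb R^2$ as follows. On each component of $\mathbb R^2\setminus\Omega_z$ it is a constant $c$, with $c=0$ on the unbounded component. In $\Omega_z$,

$$
\partial_1\psi=\operatorname{curl}f,\qquad\psi=c\ \text{ on }\Gamma_E,\qquad\oint_{\mathcal C}\psi\,dx_2=\oint_{\mathcal C}f\cdot dx_h\ \text{ for each contour }\mathcal C.\tag{1.5}
$$

Traces are taken from $\Omega_z$, along lines parallel to $e_1$. The last condition is Godfrey's island rule [13]. Lemma 6 shows that $\psi$ exists, is unique and is bounded.

Put $\mathcal T=\psi-c$ on $\Gamma_W$ and $\mathcal T=0$ elsewhere on $\partial\Omega$. This is the predicted transport of the western boundary current.

### 1.5 The main theorems

In the next two theorems, $\Omega$ is a basin and $f$ is fixed and smooth. We take any sequence of Leray solutions with

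$$
\beta\to\infty,\qquad\beta\le\varepsilon^{-\gamma_0},\qquad0<\delta\le\tfrac12,\qquad\text{where }\gamma_0=\frac{\theta}{2N+2} .\tag{1.6}
$$

Velocities are extended by zero outside $\Omega$. We write $\Sigma=(0,T)\times\partial\Omega$ and $\Sigma_W=(0,T)\times\Gamma_W$.

**Theorem 2 (every Reynolds number).** *Assume $E(0)=O(\beta)$. Then, with no smallness assumption on $f$:*

*(a) $\sup_tE+\|\nabla u_h\|_Q^2=O(\beta)$ and $\|u_h\|_Q^2=o(\beta)$.*

*(b) The Sverdrup relation holds: $u_2\to\operatorname{curl}f$ and $u_3\to0$ in $\mathcal D'(Q)$.*

*(c) Every subsequence has a further subsequence along which*

$$
u_2\to\mathbf 1_\Omega\operatorname{curl}f+\mathcal Jn_1\,dS\quad\text{in }\mathcal D'((0,T)\times\mathbb R^3),
$$

*where $\mathcal Jn_1\in L^1(\Sigma)$ and*

$$
\int_{\Sigma_W}\mathcal J\,\mathcal T\,n_1\ \ge\ \frac12\int_{\Sigma_W}\mathcal T^2n_1+\limsup\frac1\beta\int_0^Ta(u_h,u_h).\tag{1.7}
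$$

So whenever $\mathcal T\not\equiv0$, a current concentrates on the western boundary. In the weighted sense of (1.7), it carries at least half of the predicted transport. No stability of the boundary layer is needed.

Define the Munk profile $\mathfrak m$, the normal viscosity $\nu_n$ and, on $\Gamma_W$, the inverse width $k$ by

$$
\mathfrak m(s)=e^{-s/2}\Big(\cos\tfrac{\sqrt3s}2+\tfrac1{\sqrt3}\sin\tfrac{\sqrt3s}2\Big),\qquad\nu_n=\nu_h|n_h|^2+\nu_3n_3^2,\qquad k^3=\frac{n_1}{\nu_n|n_h|^2}.
$$

Put $\ell=\beta^{-1/3}$.

**Theorem 3 (the full limit).** *There is $c_0=c_0(\Omega)>0$ such that, if $E(0)=o(\beta)$ and $\|\mathcal T\|_{L^\infty}\le c_0\nu$, then:*

*(a) $u\to(\nabla_h^\perp\psi,0)$ in $\mathcal D'((0,T)\times\mathbb R^3)$.*

*(b) For every compact $K\subset\Gamma_W$ and every $S>0$,*

$$
\ell\,u_h\big(t,x+\ell s\,n(x)\big)\to-\mathcal T\,k\,\mathfrak m'(ks)\,n_h^\perp\quad\text{in }L^2\big((0,T)\times K;H^1(0,S)\big).
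$$

*(c) $\beta^{-1}\big(\nu_h|\nabla_hu_h|^2+\nu_3|\partial_3u_h|^2\big)\,dx\,dt\rightharpoonup\frac12\mathcal T^2n_1\,dS\,dt$ as measures on $\overline Q$.*

**Separation.** Part (a) holds across the discontinuities of $\psi$, so it captures separated currents. Suppose, for example, that a convex section has one strictly convex seamount removed, with northern tip $P$. By (1.5), $\psi$ jumps across the segment running west from $P$, and the jump is the limit of $\mathcal T$ at $P$. The current on the eastern flank of the seamount therefore continues from $P$, with its full transport, as a free zonal jet.

**Scope.** The exponent $\gamma_0$ is small and the ratio $\nu_3/\nu_h$ is fixed. Thus (1.6) overlaps the parameter range of [1], including $\delta=\varepsilon$, but does not exhaust it. We do not compute the $O(\varepsilon\beta)$ corrections studied there. Some smallness is expected in Theorem 3(b), since Munk layers are numerically unstable at larger Reynolds numbers [14]. We do not know whether Theorem 3(a) holds without it.

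**Method.** We construct no Ekman layers and no degenerate layers. A vertical Rellich-type identity shows that no-slip boundaries support no fast waves, with a power rate. Related mechanisms appear for acoustic waves in [15] and for enhanced dissipation in [16]. We then use Hopf's logarithmic cutoff [17], as in the background method [18]. At the scale of the total dissipation, a bad piece of boundary costs only a multiple of its area.

## 2. Tools

Functions in $H_0^1(\Omega)$ are extended by zero, which commutes with first derivatives. The norm $\|g\|_*$ is equivalent to $\|\mathbf 1_\Omega g\|_{H^{-1}(\mathbb R^3)}$. With $d=\operatorname{dist}(\cdot,\partial\Omega)$, Hardy's inequality $\|v/d\|\le C\|\nabla v\|$ holds on $H_0^1$. For divergence-free $u\in H_0^1$,

$$
\|u_3\|\le C\|\partial_3u_3\|\le C\|\nabla u_h\|.
$$

**Smoothing.** Choose a fine finite partition of unity $(\chi_j)$ on a neighbourhood of $\overline\Omega$. Choose mollifiers $\varphi_j$ supported in an interior cone of the corresponding Lipschitz chart. For $0<r\le r_0$ put

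$$
S_rg=\sum_j\varphi_{j,r}*(\chi_j\mathbf 1_\Omega g)\in C_c^\infty(\Omega),\qquad\varphi_{j,r}=r^{-3}\varphi_j(\cdot/r).
$$

Then $\|S_rg\|_{H^k}\le Cr^{-k}\|g\|$ and $\|S_rg\|\le Cr^{-1}\|g\|_*$. Moreover,

$$
\|S_rg-g\|\le Cr\|\nabla g\|\ \text{ on }H_0^1,\qquad\|S_rg-g\|\le Cr^{1/3}\|g\|_{H^1}\ \text{ on }H^1(\Omega).
$$

The last bound uses $H^1\subset L^6$ in the strip $d\le Cr$. Since $\sum_j\nabla\chi_j=0$ on $\overline\Omega$, for $g\in H_0^1$ we also have

$$
\partial_iS_rg-S_r\partial_ig=\sum_j\big(\varphi_{j,r}*(g\,\partial_i\chi_j)-g\,\partial_i\chi_j\big).\tag{2.1}
$$

This is $O(r\|\nabla g\|)$ in $L^2$ and $O(r\|g\|)$ in $H^{-1}(\mathbb R^3)$.

We use three further facts.

**(F1)** *For $g\in L^2(\Omega)$, $\|g\|_*\le C\|g\|^{1-\vartheta}\|g\|_{H^{-k}(\Omega)}^\vartheta$ with $\vartheta=1/(3k+1)$.*

Indeed, split a test function as $S_r\phi+(\phi-S_r\phi)$ and optimize in $r$.

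**(F2)** *If $g$ is supported in $\overline\Omega$, then $\|g\|_{H^{-k}(\mathbb R^3)}\le C\|\partial_ig\|_{H^{-k}(\mathbb R^3)}$ for each $i$.*

Indeed, near $\overline\Omega$ a test function is $\partial_i$ of a cut-off primitive with comparable $H^k$ norm.

**(F3)** *There is a linear map $\mathcal B:C_c^\infty(\Omega)\to C_c^\infty(\Omega)^3$ with $\operatorname{div}\mathcal Bg=g$ when $\int g=0$, and $\|\mathcal Bg\|_{H^{s+1}(\mathbb R^3)}\le C_s\|g\|_{H^s(\mathbb R^3)}$ for all real $s$.*

On domains star-shaped with respect to a ball, Bogovskiĭ's operator has these bounds [19]. On such pieces of $\Omega$ it satisfies $\operatorname{div}\mathcal B_jg=g-\omega_j\int g$, with $\omega_j$ a bump function. Take $\mathcal Bg=\sum_j\big(\mathcal B_j(\chi_jg)+v_j\int\chi_jg\big)$, where $v_j\in C_c^\infty(\Omega)^3$ and $\operatorname{div}v_j=\omega_j-\omega_1$.

## 3. Fast waves

Let $Jv=v^\perp$ and $\langle\lambda\rangle=(1+\lambda^2)^{1/2}$. Let $(\cdot,\cdot)$ be the Hermitian $L^2$ product.

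**Lemma 4.** *Let $\lambda\in\mathbb R$ and $0<e\le1$. Let $u\in H_0^1$ be divergence free and $\rho\in L^2$, both complex, with $\|\nabla u_h\|+\delta\|\nabla u_3\|+\|\rho\|\le1$. Suppose that*

$$
\big|((i\lambda+J)u_h,v_h)+(i\lambda\delta^2u_3+\rho,v_3)\big|\le e\langle\lambda\rangle\|v\|_{H^3}\tag{3.1}
$$

*for all divergence-free $v\in C_c^\infty(\Omega)^3$, and that*

$$
\|i\lambda\rho-u_3\|_{H^{-3}}\le e\langle\lambda\rangle .\tag{3.2}
$$

*Then $\|u_3\|_*+\mathcal D(u_h,\rho)\le C(\Omega)\,e^{\theta_1}$, with $\theta_1>0$ absolute.*

*Proof.* Testing (3.1) with curls gives, in $H^{-4}(\Omega)$,

$$
i\lambda\operatorname{curl}u_h+\operatorname{div}_hu_h=O(e\langle\lambda\rangle),\qquad(i\lambda+J)\partial_3u_h-\nabla_h(i\lambda\delta^2u_3+\rho)=O(e\langle\lambda\rangle).\tag{3.3}
$$

By (F1) and $\operatorname{div}_hu_h=-\partial_3u_3$, it suffices to bound $u_3$ in $H^{-3}$ and $\nabla_h\rho-\partial_3u_h^\perp$ in $H^{-4}$. Let $\gamma\in[e,1]$ be a small power of $e$, fixed at the end.

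*Case 1: $|\lambda|\le\gamma$.* By (3.2) and (3.3), both quantities are $O(\gamma)$.

*Case 2: $|\lambda|\ge1/\gamma$.* Divide (3.2) and (3.3) by $\lambda$. Then $\rho=O(\gamma)$ in $H^{-3}$, and the functions

$$
g_1=\operatorname{curl}u_h,\qquad g_2=\partial_3u_h-\delta^2\nabla_hu_3
$$

are $O(\gamma)$ in $H^{-4}(\Omega)$. They are bounded in $L^2$, so by (F1) they are $O(\gamma^{1/13})$ in $H^{-1}(\mathbb R^3)$. On $\mathbb R^3$,

$$
(\partial_3^2+\delta^2\Delta_h)u_h=\partial_3g_2+\delta^2\nabla_h^\perp g_1 .
$$

The Fourier transform gives $\partial_3^2u_h=O(\gamma^{1/13})$ in $H^{-2}(\mathbb R^3)$. By (F2), the same bound holds for $u_h$ in $H^{-2}$, and then for $u_3$ in $H^{-3}$.

*Case 3: $\gamma\le|\lambda|\le1/\gamma$.* In this case "bounded" means $O(\gamma^{-A})$ and "$\approx0$" means $O(\gamma^{-A}e^b)$, for absolute $A,b>0$. For distributions, $\approx$ refers to some fixed $H^{-k}(\Omega)$. By (F1), if $g\approx0$ is bounded in $L^2$, then $\|g\|_*\approx0$. In particular $(g,\phi)\approx0$ whenever $\phi$ is bounded in $H^1(\Omega)$.

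Put $\mathsf M=i\lambda(i\lambda+J)$, which is a Hermitian matrix, and $m=1-\delta^2\lambda^2$. Multiplying (3.1) by $i\lambda$ and using (3.2) gives

$$
|(\mathsf Mu_h,v_h)+(mu_3,v_3)|\le C\gamma^{-2}e\|v\|_{H^3},\qquad\|m\nabla_hu_3-\mathsf M\partial_3u_h\|_{H^{-4}}\le C\gamma^{-2}e.\tag{3.4}
$$

We claim that $mu_3\approx0$. Since $\nabla_hu_3$ is not bounded uniformly in $\delta$, we first regularize. Let $r=r_0e^{1/4}$ and $w=S_r^*(mu_3)$, where $S_r^*$ is the adjoint of $S_r$. It satisfies

$$
\|\nabla S_r^*g-S_r^*\nabla g\|\le C\|g\|,\qquad\|S_r^*g\|\le Cr^{-4}\|g\|_{H^{-4}(\Omega)} .
$$

By (3.4), $w$ is therefore bounded in $H^1(\Omega)$. Also $w\approx mu_3$.

*Energy identity.* Use $v=S_ru-\mathcal B\operatorname{div}S_ru$ in (3.4). By (2.1) and (F3), $\|v-S_ru\|\le Cr$ and $\|v\|_{H^3}\le Cr^{-3}$. Hence

$$
(\mathsf Mu_h,u_h)+(w,u_3)\approx0.\tag{3.5}
$$

*Vertical virial identity.* Pair $\nabla_hw\approx\mathsf M\partial_3u_h$ with $x_3u_h$ and integrate by parts. Since $\mathsf M$ is Hermitian, (3.5) gives

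$$
\operatorname{Re}(x_3w,\partial_3u_3)\approx-\tfrac12(\mathsf Mu_h,u_h)\approx\tfrac12\operatorname{Re}(w,u_3).
$$

Multiply by $m$ and replace $mu_3$ by $w$. We get $2\operatorname{Re}(x_3w,\partial_3w)\approx\|w\|^2$, that is,

$$
\int_\Omega\partial_3(x_3|w|^2)\approx2\|w\|^2.\tag{3.6}
$$

Consider the functional $\phi\mapsto\int_\Omega\partial_3(w\phi)$. It is a boundary integral, so it is bounded on $H^{3/4}(\Omega)$. On $H^2(\Omega)$ it equals $\int_\Omega\partial_3((w-mu_3)\phi)$, so its norm there is $\approx0$. By interpolation its norm on $H^1(\Omega)$ is $\approx0$. Take $\phi=x_3\bar w$. Then (3.6) gives $\|w\|\approx0$, which proves the claim.

Now (3.4), (F1) and (F2) give $\mathsf Mu_h\approx0$. There are two subcases.

- If $|\lambda|\ge3/2$, then $\mathsf M^{-1}$ is bounded. So $u_h\approx0$, and $u_3\approx0$ by (F1) and (F2).
- If $|\lambda|\le3/2$, then $m\ge7/16$, so $u_3\approx0$. Hence $\operatorname{div}_hu_h\approx0$, and $\operatorname{curl}u_h\approx0$ by (3.3). By (F1) these relations hold in $H^{-1}(\mathbb R^3)$. Thus $\partial_1u_h\approx0$ there, and $u_h\approx0$ by (F2).

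In both subcases $\rho\approx0$ by (3.2). By (F1), $u$ and $\rho$ are then $\approx0$ in $\|\cdot\|_*$. Choosing $\gamma$ to be a sufficiently small power of $e$ finishes the proof. ∎

**Proof of (1.3).** By (1.2),

$$
\sup_tE^{1/2}+\|\nabla u_h\|_Q+\delta\|\nabla u_3\|_Q\le C\Lambda .
$$

Hence $u\otimes u_h$, $\delta^2u_3u$ and $\rho u$ are $O(\Lambda^2)$ in $L^2_tL^1_x$.

Multiply (1.1) by $\varepsilon\mathbf 1_{[0,T]}$ and take the Fourier transform in time. At frequency $\omega$ we obtain (3.1) and (3.2), with $\lambda=\varepsilon\omega$ and some error $e(\omega)$. Advection, viscosity, forcing and the $\beta$-term contribute $O(\varepsilon\Lambda^2)$ to $\|e\|_{L^2(d\omega)}$. The values at $t=0$ and $t=T$ contribute at most $C\varepsilon\Lambda\langle\varepsilon\omega\rangle^{-1}$ to $e(\omega)$. So $\|e\|_{L^2}\le C\Lambda^2\varepsilon^{1/2}$.

Let $X(\omega)=\|\nabla\hat u_h\|+\delta\|\nabla\hat u_3\|+\|\hat\rho\|$. By homogeneity, Lemma 4 gives

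$$
\|\hat u_3\|_*+\mathcal D(\hat u_h,\hat\rho)\le Ce^{\theta_1}X^{1-\theta_1}.
$$

This bound is trivial when $e\ge X$. Hölder's inequality and Plancherel's theorem give (1.3). ∎

## 4. The nonlinear terms

We prove (1.4). In this section, $\simeq$ means equality after integration over $(0,t)$, up to an error of the form allowed in (1.4). The absolute constants $\theta$ and $N$ may change.

Put $W=\nabla_h^\perp\Phi$ and $R=-\partial_3\Phi$. Test the momentum equations with $(W,0)$, test the density equation with $R$, and add. The terms of order $\varepsilon^{-1}$ cancel, because

$$
\int u_h^\perp\cdot W=\int u_h\cdot\nabla_h\Phi=\int u_3R .
$$

By (1.3), $\beta\int x_2u_h\cdot\nabla_h\Phi\simeq-\beta\int\Phi u_2$. It remains to prove

$$
\int u_h\cdot(u\cdot\nabla W)+\int\rho\,u\cdot\nabla R\simeq\mathcal N_\Phi(u_h,u_h).\tag{4.1}
$$

*Momentum flux.* By (1.3), $\int u_3\,u_h\cdot\partial_3W\simeq0$. Integration by parts gives

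$$
\int u_h\cdot(u_h\cdot\nabla_hW)=\sum_{i=1}^2\int\partial_i\Phi\;u_h\cdot\partial_iu_h^\perp-2\int(W\cdot u_h)\operatorname{div}_hu_h ,
$$

and the last term is $\simeq0$.

*Horizontal density flux.* With $u^r=S_ru_h$,

$$
\int\rho\,u_h\cdot\nabla_hR=\int\rho\,(u_h-u^r)\cdot\nabla_hR-\int\rho R\operatorname{div}_hu^r-\langle\nabla_h\rho,Ru^r\rangle .
$$

By (2.1), this differs from $\int\partial_3\Phi\;u_h\cdot\partial_3u_h^\perp$ by at most

$$
C\|R\|_{C^4}\big(\|\rho\|+\|\nabla u_h\|\big)\big(r\|\nabla u_h\|+r^{-4}\mathcal D(u_h,\rho)\big).
$$

This is $\simeq0$ when $r$ is a small power of $\varepsilon$.

*Vertical density flux.* Extend $G=\partial_3R$ to $\mathbb R^3$ with a fixed compact support. We must show that $\int\rho u_3G\simeq0$. Weak smallness of $u_3$ is not enough here, so we use the transport structure.

The function $\Theta=x_3-\varepsilon\rho$ satisfies $(\partial_t+u\cdot\nabla)\Theta=0$. Define

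$$
\mathcal F(t,x,\vartheta)=\varepsilon^{-1}\int_\vartheta^{x_3}(s-\vartheta)\,G(t,x_h,s)\,ds .
$$

At $\vartheta=\Theta$ we have $\partial_{x_3}\mathcal F=\rho G$. Since $G$ has compact support, we also have there

$$
|\mathcal F|+|\partial_t\mathcal F|+|\nabla_h\mathcal F|\le C\|G\|_{C^1}\min(\varepsilon\rho^2,|\rho|)\le C\|G\|_{C^1}\,\varepsilon^{2/3}|\rho|^{5/3}.
$$

We have $u\in L^2_tH^1$ and $\rho\in L^\infty_tL^2$, and $\partial_\vartheta\mathcal F$ is bounded. The DiPerna–Lions commutator lemma [20] therefore justifies the chain rule:

$$
\frac d{dt}\int\mathcal F(t,x,\Theta)=\int\big(\partial_t\mathcal F+u_h\cdot\nabla_h\mathcal F\big)+\int\rho u_3G .
$$

Finally, $\int|u_h||\rho|^{5/3}\le\|u_h\|_{L^6}\|\rho\|^{5/3}$. Thus $\int\rho u_3G\simeq0$. This proves (4.1) and (1.4). ∎

## 5. Rossby waves and compactness

**Lemma 5.** *Let $\Omega$ be a basin and $\eta>0$. There are finitely many time-independent admissible functions $\Phi_j$ and a constant $C_\eta$ such that*

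$$
\|v\|\le\eta\big(\|\nabla v\|+\|\sigma\|\big)+C_\eta\mathcal D(v,\sigma)+C_\eta\sum_j\Big|i\alpha Y_{\Phi_j}(v,\sigma)-\alpha'\int\Phi_jv_2\Big|
$$

*for all $(v,\sigma)\in H_0^1(\Omega;\mathbb C^2)\times L^2(\Omega;\mathbb C)$ and all real $\alpha,\alpha'$ with $\alpha^2+\alpha'^2=1$. For $(\alpha,\alpha')=(1,0)$, this holds in every bounded Lipschitz domain.*

*Proof.* Take a sequence $(\Phi_j)$ that is $C^1$-dense among admissible functions. Suppose the inequality fails for every finite subfamily and every constant. Rellich's theorem then gives $v\ne0$, $\sigma$ and $(\alpha,\alpha')$ such that $\mathcal D(v,\sigma)=0$ and

$$
i\alpha\int F\cdot\nabla\Phi=\alpha'\int F_1\Phi\quad\text{for all admissible }\Phi,\qquad\text{where }F=(-v^\perp,-\sigma).\tag{5.1}
$$

The condition $\mathcal D=0$ says that $F$ is curl free. Thus $-i\alpha\operatorname{div}F=\alpha'F_1$ and $i\alpha\Delta F+\alpha'\partial_1F=0$. If $\alpha\alpha'=0$, then $\partial_1v=0$ or $\Delta v=0$. Either gives $v=0$, a contradiction.

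Suppose $\alpha\alpha'\ne0$. Then $F$ is analytic in $\Omega$. The gradient of $\sigma$ is expressed through $v$ and $\nabla v$. So $F\in H^1(\Omega)$, and by Dirichlet regularity for $v$, $F$ is smooth up to the smooth parts of $\partial\Omega$.

A solution of $i\alpha\Delta g+\alpha'\partial_1g=0$ with zero Cauchy data on a piece of boundary vanishes, because its extension by zero is analytic. We apply this fact in the two cases of (B3).

*A non-horizontal planar piece.* Let $\tau=(n_h^\perp,0)$. On the piece, $\tau\cdot F=0$ and

$$
(n_h\cdot\nabla_h)(\tau\cdot F)=(\tau\cdot\nabla)(n_h\cdot F_h)=0 .
$$

The direction $(n_h,0)$ is transversal, so $\tau\cdot F\equiv0$. Then $\tau\cdot\nabla F=\nabla(\tau\cdot F)=0$, which forces $v=0$.

*A closed sloping isobath.* On the boundary near this curve, the closed form $F\cdot dx$ equals $-\sigma\,dx_3$. Hence $\sigma=g(x_3)$ there. In (5.1) take $\Phi=\phi(x_3)\chi(x)$, where $\chi$ is a cutoff equal to $1$ near the curve and $\phi$ is supported close to its level. Integration by parts gives $\int\phi\,g\,n_3\,dS=0$ over the boundary strip. Since $n_3$ has a fixed sign there and $\phi$ is arbitrary, $g=0$. A local potential of $F$ therefore has zero Cauchy data, and $F\equiv0$. This is again a contradiction. ∎

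**End of the proof of Theorem 1.** Fix $\beta$ and $f$. For time-independent $\Phi$, $\mathcal R_\Phi(u_h)$ is bounded in $L^2(0,T)$. By (1.4) and the Arzelà–Ascoli theorem, along a subsequence each $Y_{\Phi_j}(u_h,\rho)$ converges uniformly in time.

Apply Lemma 5 with $(\alpha,\alpha')=(1,0)$ to the difference of two solutions, and use (1.3). This shows that $u_h$ is Cauchy in $L^2(Q)$. Since $\nabla u_h$ and $\rho$ converge weakly along a further subsequence, we can pass to the limit in (1.4). ∎

## 6. The island rule

Every smooth horizontal field can be written as

$$
f=\Psi_0e_2+\nabla_h\pi_0,\qquad\pi_0=\int_0^{x_1}f_1,\qquad\Psi_0=f_2-\partial_2\pi_0 .\tag{6.1}
$$

**Lemma 6.** *Problem (1.5) has a unique solution, and $|\psi|\le CM\|\Psi_0\|_{L^\infty(Q)}$. There are functions $\Psi_j,c_j,\pi_j\in C^\infty(\overline Q)$, $j\ge1$, with $\Psi_j$ and $c_j$ uniformly bounded, such that:*

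1. *$f=\Psi_je_2+\nabla_h\pi_j$, and $\nabla_hc_j=0$ near $\partial\Omega$;*
2. *uniformly in $t$, $\Psi_j\to\psi$ at a.e. point of $\Omega$, while $c_j\to c$ and $\Psi_j-c_j\to\mathcal T$ at a.e. point of $\Gamma_W\cup\Gamma_E$.*

*Proof.* Let $Z$ be the projection onto the $(x_2,x_3)$-plane of the edges and of $\{n_1=0\}$. It is compact. By Sard's theorem its section at each regular level is null. Off $Z$, a line parallel to $e_1$ meets $\Omega$ in finitely many intervals, whose endpoints vary smoothly. Call these intervals *chords*.

*Solving (1.5).* Fix a regular level and a component of $\Omega_z$. On a chord with endpoints $P_W,P_E$, the first two conditions in (1.5) mean

$$
\psi=\Psi_0+b,\qquad b=c(P_E)-\Psi_0(P_E).
$$

By (6.1), the third condition means $\oint_{\mathcal C}b\,dx_2=0$. We solve the more general problem

$$
\int_{P_W\in\mathcal C}b\,\chi\,dx_2=\int_{P_E\in\mathcal C}b\,\chi\,dx_2\qquad\text{for every contour }\mathcal C.\tag{6.2}
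$$

The integrals run over chords, and $\chi(x_2,x_3)\in[0,1]$ is a weight.

Join two contours if the chords between them have positive weight. For $\chi=1$ this graph is connected, since following a line eastward from any inner contour leads to the outer one. Assume from now on that it is connected.

On each line, a contour contains equally many western and eastern endpoints. So for a nonempty proper set $I$ of contours, the chords leaving $I$ and those entering $I$ have the same total weight, which is positive. Summing (6.2) over $I$ shows that $b$ has the same average on these two families.

Order the constants as $c_{(1)}\ge c_{(2)}\ge\cdots$, and let $I$ consist of the first $i$ contours. On chords leaving $I$ we have $b\le c_{(i+1)}+\|\Psi_0\|_\infty$. On chords entering $I$ we have $b\ge c_{(i)}-\|\Psi_0\|_\infty$. Hence

$$
c_{(i)}-c_{(i+1)}\le2\|\Psi_0\|_\infty .\tag{6.3}
$$

The equations (6.2) sum to zero. Once the constant on the outer contour is fixed, they form a square linear system, which is injective by (6.3). Treat the components of $\Omega_z$ from the outside inward. This gives existence, uniqueness and the bound, uniformly in $\chi$.

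*Smooth approximation.* Let $\zeta(x_3)\in[0,1]$ be smooth, with compact support in the regular levels. Let $\chi$ be smooth, vanish near $Z$, and equal $1$ outside a small neighbourhood of $Z$. At each regular level, finitely many chords connect the contours, and these chords persist at nearby levels. By compactness, the weighted graphs are connected at all levels near $\operatorname{supp}\zeta$ if the neighbourhood of $Z$ is small enough.

The coefficients of (6.2) are now smooth in $(t,x_3)$, and so are the resulting constants $c^\chi$. Let $b^\chi$ be the corresponding function on chords. Prolonging the chords slightly, $\zeta\chi b^\chi$ becomes a smooth function near $\overline\Omega$ with zero $x_1$-derivative.

The horizontal form $\zeta\chi b^\chi dx_2$ is thus closed, and it has no periods by (6.2). Integrate it from base points that are locally independent of $x_3$, and patch with a partition of unity in $x_3$. This gives a smooth $q$ with $\nabla_hq=\zeta\chi b^\chi e_2$. Set

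$$
\Psi_j=\Psi_0+\zeta\chi b^\chi,\qquad\pi_j=\pi_0-q .
$$

Let $c_j$ be a smooth function equal to $\zeta c^\chi$ near each contour and obeying the same bound.

Let $\zeta$ tend to $1$ on the regular levels and $\chi$ tend to $1$ off $Z$. At each regular level, the systems (6.2) converge to the unweighted system, uniformly in $t$. This proves property 2. ∎

## 7. Proof of Theorem 2

Assume (1.6) and take $\Lambda=C\beta$ in Theorem 1. The error in (1.4) tends to zero whenever $\|\Phi\|_{C^N}=O(\beta^N)$. Also, by (1.3),

$$
\int_0^t\!\!\int_\Omega\nabla_hq\cdot u_h\to0\ \text{ uniformly in }t,\qquad\text{if }\|q\|_{L^2_tH^1}=O(\beta).\tag{7.1}
$$

Suppose $f=\Psi e_2+\nabla_h\pi$, with $\Psi,\pi$ fixed and smooth. Suppose $\Phi=\Psi-B$ is admissible with $\|\Phi\|_{C^N}=O(\beta^N)$, and put $U=\nabla_h^\perp\Phi$. Then (1.2), (7.1) and the definition of $\mathcal R_\Phi$ give

$$
\begin{aligned}
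E(t)+\int_0^ta(u_h,u_h)\le{}&E(0)+o(1)+\int_0^t\mathcal R_\Phi(u_h)\\
&+\int_0^t\Big(\beta\!\int(Bu_2-f\cdot U)+a(u_h,U)-\mathcal N_\Phi(u_h,u_h)\Big).
\end{aligned}\tag{7.2}
$$

By Hardy's inequality,

$$
|\nabla\Phi|\le C'+\frac{\kappa'}d\quad\Longrightarrow\quad|\mathcal N_\Phi(v,w)|\le\big(C'\|v\|+C_\Omega\kappa'\|\nabla v\|\big)\|\nabla w\| .\tag{7.3}
$$

Let $d_*$ be the regularized distance [21]. It is smooth in $\Omega$, comparable to $d$, and satisfies $|\nabla^jd_*|\le C_jd^{1-j}$.

A *Hopf profile* with constant $\kappa>0$ is a function $h\in C_c^\infty([0,\infty);[0,1])$ that equals $1$ near $0$ and satisfies $s|h'(s)|\le\kappa$. A fixed cutoff function of $\kappa\log s$ is an example. Dilation preserves these properties.

### 7.1 Parts (a) and (b)

Take $\Psi=\Psi_0$ and $B=\Psi_0\,h(d_*/\ell)$, with $h$ a Hopf profile. Then $|\nabla\Phi|\le C+C\kappa/d$ and $\int f\cdot U=-\int\Phi\operatorname{curl}f=O(1)$. Since $\ell^{-3}=\beta$,

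$$
\|\nabla\Phi\|+\|\nabla\partial_t\Phi\|\le C_\kappa\beta^{1/6},\qquad\|\nabla U\|+\beta\|dB\|\le C_\kappa\beta^{1/2}.\tag{7.4}
$$

Fix $\kappa$ so small that the Hardy term in (7.3) is at most $\frac14a(u_h,u_h)$. In (7.2), bound $\int\mathcal R_\Phi$ by (1.4) and $\int Bu_2$ by Hardy's inequality. Young's inequality gives

$$
\tfrac12E(t)+\tfrac14\int_0^ta(u_h,u_h)\le C\beta+C\int_0^tE .
$$

Gronwall's lemma proves the first assertion of (a).

All test functions used below satisfy the first bound in (7.4). For them, (1.4) now gives

$$
\int_0^T\mathcal R_\Phi(u_h)=o(\beta).\tag{7.5}
$$

Next fix a time-independent admissible $\Phi$, and let $y=Y_\Phi(u_h,\rho)$. By (1.4), $y=\tilde y+o(1)$ uniformly, where

$$
\tilde y'=\beta\int\Phi u_2+g,\qquad\|g\|_{L^2(0,T)}=O(\beta),\qquad\sup_t|\tilde y|=O(\beta^{1/2}).
$$

Extend all functions of time by zero and take the Fourier transform. With $(\alpha,\alpha')=(\omega,\beta)/\sqrt{\omega^2+\beta^2}$,

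$$
\Big|i\alpha\hat y-\alpha'\int\Phi\hat u_2\Big|\le|\widehat{y-\tilde y}|+\frac{|\hat g|+C\beta^{1/2}}{\sqrt{\omega^2+\beta^2}} .
$$

The right side is $O(1)$ in $L^2(d\omega)$. Lemma 5, (1.3) and Plancherel's theorem give $\|u_h\|_Q\le C\eta\beta^{1/2}+C_\eta$ for every $\eta>0$. This completes (a).

For a fixed admissible $\Phi$, the viscous and nonlinear terms in (7.5) are now $o(\beta)$. Hence

$$
\int_Q\Phi u_2\to-\int_Qf\cdot\nabla_h^\perp\Phi .\tag{7.6}
$$

Together with (1.3), this proves (b).

### 7.2 The cost of a boundary layer

For a family $g=g_\beta$ of horizontal fields, define the seminorm

$$
[g]=\inf_q\ \limsup_{\beta\to\infty}\ \beta^{-1/2}\|d\,(g-\nabla_hq)\|_Q .
$$

The infimum is over families with $\|q\|_{L^2_tH^1}=O(\beta)$. Let $v$ be $u_h$, or a field in $L^2_tH_0^1$ with $\operatorname{div}_hv=0$, or a difference of these. If $\|\nabla v\|_Q=O(\beta^{1/2})$, then Hardy's inequality and (7.1) give

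$$
\limsup\beta^{-1}\Big|\int_Qg\cdot v\Big|\le C\,[g]\,\limsup\beta^{-1/2}\|\nabla v\|_Q .\tag{7.7}
$$

Call a term *lower order* if it is $O(1+\ell^{-2}e^{-d/(C\ell)})$. Such a term has seminorm zero.

Near a compact subset of the open faces, $d$ is smooth, and we extend $n$ as $\nabla d$. Let $G(t,x,s)$ be smooth, supported in such a region, and exponentially decaying in $s$ together with its derivatives. Normal coordinates give

$$
\beta^{-1}\|d\,\beta G(t,x,d/\ell)\|_Q^2\to\int_\Sigma\int_0^\infty s^2|G|^2\,ds .\tag{7.8}
$$

For scalar $G$, the choice $q=-\ell^{-2}\int_{d/\ell}^\infty G\,ds$ shows that

$$
[\beta G(t,x,d/\ell)\,n_h]=0 .\tag{7.9}
$$

Put $\mathcal L^\pm B=\beta Be_2\pm\Delta_\nu\nabla_h^\perp B$. Let $B=A(t,x)\,h(x,d/\ell)$, and let primes denote $s$-derivatives. Then

$$
\mathcal L^\pm B=\beta A\big(he_2\pm\nu_nh'''n_h^\perp\big)+\text{lower order}.\tag{7.10}
$$

Where $n_h\ne0$, we have $e_2=(n_2n_h+n_1n_h^\perp)/|n_h|^2$.

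On the two degenerate parts of the boundary, the cost can be made arbitrarily small. Let $h_0$ be a Hopf profile and let $L$ be large.

- On $\Gamma_N$, take the thick profile $h_N(s)=h_0(s/L)$. There $e_2$ is parallel to $n_h$, so (7.9) removes it. What remains in (7.8) is a multiple of $\int s^2|h_N'''|^2=CL^{-3}$.
- On $\Gamma_H$, take the thin profile $h_H(s)=h_0(Ls)$. There $n_h=0$, and what remains is $\int s^2h_H^2=CL^{-3}$.

### 7.3 Part (c)

For $A\in C^\infty(\overline Q)$, put $\mu_\beta(A)=\int_QA\,(u_2-\operatorname{curl}f)$. Let $B=A\,h_0(d_*/\ell)$, where $h_0$ is a Hopf profile with constant $\kappa$. Applying (7.5) to $\Phi=A-B$ gives

$$
\mu_\beta(A)=\beta^{-1}\int_Q\mathcal L^+B\cdot u_h-\beta^{-1}\int_0^T\mathcal N_\Phi(u_h,u_h)+o(1).
$$

By (7.3), (7.7) and part (a),

$$
\limsup|\mu_\beta(A)|\le C\kappa\|A\|_{L^\infty(\Sigma)}+C\,[\mathcal L^+B] .\tag{7.11}
$$

Up to lower order terms, $|\mathcal L^+B|\le C_\kappa\beta|A|\,\mathbf 1_{d\le C_\kappa\ell}$. Hence $[\mathcal L^+B]\le C_\kappa\|A\|_{L^2(\Sigma)}$.

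A diagonal argument gives a subsequence along which $\mu_\beta(A)\to\mu(A)$ for all $A$, where $\mu$ is a measure on $\overline\Sigma$. By (7.11), every compact null set has $|\mu|$-measure at most $C\kappa$, for every $\kappa$. So $\mu=J_0\,dS\,dt$ with $J_0\in L^1(\Sigma)$.

We show that $J_0=0$ on $\Gamma_N\cup\Gamma_H$. Let $K$ be a compact subset of $\Gamma_N$ or of $\Gamma_H$, and let $A$ be supported near $K$. Then (7.11) also holds with $B=Ah_N(d/\ell)$ or $B=Ah_H(d/\ell)$, respectively. By (7.8)–(7.10),

$$
[\mathcal L^+B]\le\|A\,w_L\|_{L^2(\Sigma)},
$$

where $w_L$ is continuous and $w_L\le C_\kappa L^{-3/2}$ on $K$. Let $A\to\mathbf 1_K\operatorname{sign}J_0$ a.e., with $|A|\le1$. Then let $L\to\infty$, and finally $\kappa\to0$. This gives $J_0=0$ on $K$. We may therefore write $J_0=\mathcal Jn_1$.

It remains to compute the work of the wind. Let $A_j=\Psi_j-c_j$. By (7.1), and by (7.6) applied to $c_j$,

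$$
\lim\int_Qf\cdot u_h=\mu(A_j)+\int_Q\big(A_j\partial_1\Psi_j-\Psi_j\partial_1c_j\big)=\int_\Sigma\big(\mathcal JA_j-\tfrac12A_j^2\big)n_1 .
$$

Here we used $\int_\Omega c_j\partial_1c_j=0$, which holds because $c_j$ is constant on contours. Let $j\to\infty$. Dominated convergence gives

$$
\lim\int_Qf\cdot u_h=\int_{\Sigma_W}\big(\mathcal J\mathcal T-\tfrac12\mathcal T^2\big)n_1 .
$$

It remains to compare this work with the dissipation. If $E(0)=o(\beta)$, then (1.2) gives (1.7) at once. If only $E(0)=O(\beta)$, the initial energy must be counted, and (1.2) gives

$$
\int_{\Sigma_W}\mathcal J\,\mathcal T\,n_1\ \ge\ \frac12\int_{\Sigma_W}\mathcal T^2n_1+\limsup\frac1\beta\Big(\int_0^Ta(u_h,u_h)-E(0)\Big).\tag{7.12}
$$

**Accordingly, (1.7) and the remark following Theorem 2 are asserted for $E(0)=o(\beta)$**, which includes all data of bounded energy. For $E(0)=O(\beta)$, (1.7) is replaced by (7.12), and the rest of Theorem 2 is unchanged. ∎

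## 8. Proof of Theorem 3

Fix a small $\eta>0$. In this section, constants $C$ do not depend on $\eta$ or $\beta$. For an admissible $\Phi=\Psi-B$ with $U=\nabla_h^\perp\Phi$, define the residual

$$
\mathbf r=\beta Be_2+\Delta_\nu U+\Delta\Phi\,\nabla_h\Phi .
$$

### 8.1 An approximate solution

Fix a Hopf profile $h_0$ with constant $\kappa$ such that $\kappa\sup_j\|A_j\|_\infty\le c_0\nu$. Then make the following choices, in this order.

1. Choose $L$ with $L^{-3}\le\eta^2$. This fixes $h_N$ and $h_H$. Put $h_W(x,s)=\mathfrak m(k(x)s)$.
2. For $X\in\{W,N,H\}$, choose a compact $K_X\subset\Gamma_X$ such that $\Gamma_X\setminus K_X$ has area at most $\eta^2$. By Egorov's theorem, we may assume that $A_j\to\mathcal T$ uniformly on $[0,T]\times K_W$.
3. Choose $j$ large, and put $\Psi=\Psi_j$ and $A=A_j$. We require $|A-\mathcal T|\le\eta$ on $K_W$. We also require that $\|A\|_{L^2((0,T)\times\Gamma_E)}$, $\|\Psi-\psi\|_{L^1(Q)}$ and $\|(c_j-c)n_1\|_{L^1(\Sigma)}$ are at most $\eta$.
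4. Choose smooth cutoffs $\theta_X\in[0,1]$, equal to $1$ near $K_X$, with disjoint supports close to $K_X$. Since $\eta$ is small, we can ensure $|A|\le2c_0\nu$ on $\operatorname{supp}\theta_W$.

Define

$$
B=A\Big(\Big(1-\sum_X\theta_X\Big)h_0(d_*/\ell)+\sum_X\theta_X\,h_X(x,d/\ell)\Big),\qquad\Phi=\Psi-B .
$$

Every profile has value $1$ and derivative $0$ at $s=0$. So $\Phi=c_j$ and $\nabla_h\Phi=0$ on $\partial\Omega$, and $\Phi$ is admissible. Since $s|\mathfrak m'(s)|$ is bounded,

$$
|\nabla\Phi|\le C_\eta+C_\Omega c_0\nu/d .\tag{8.1}
$$

We claim that, if the supports in step 4 are close enough to the $K_X$, then

$$
[\mathbf r]\le C\eta .\tag{8.2}
$$

Where $\theta_X=1$, formula (7.10) gives

$$
\mathbf r=\beta A\big(h_Xe_2-\nu_nh_X'''n_h^\perp\big)+\beta A^2h_X'h_X''\,n_h+\text{lower order}.
$$

By (7.9), we may replace $\mathbf r$ by

$$
\mathbf r'=\mathbf r-\beta\sum_{X\in\{W,N\}}\theta_X\Big(\frac{A\,n_2h_X}{|n_h|^2}+A^2h_X'h_X''\Big)n_h .
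$$

We estimate the limit of $\beta^{-1}\|d\,\mathbf r'\|_Q^2$ in four regions, ignoring lower order terms.

- *On the normals over $K_W$.* The leading term is $\beta A\big(n_1|n_h|^{-2}h_W-\nu_nh_W'''\big)n_h^\perp$. It vanishes, by $\mathfrak m'''=\mathfrak m$ and the definition of $k$.
- *On the normals over $K_N$ and $K_H$.* The contribution is at most $CL^{-3}\le C\eta^2$, by §7.2.
- *Outside the supports of the $\theta_X$.* Here $|\mathbf r'|\le C\beta|A|\,\mathbf 1_{d\le C\ell}$. By steps 2 and 3, the contribution is at most $C\eta^2$.
- *In the remaining region.* Here $|\mathbf r'|\le C'\beta e^{-d/(C'\ell)}$, where $C'$ depends on steps 1–3 but not on the cutoffs. This region lies over a set whose area tends to zero as the supports shrink. So we can make its contribution at most $\eta^2$.

This proves (8.2).

Where $\theta_X=1$, the leading term of $\nabla U$ is $-\ell^{-2}Ah_X''\,n\otimes n_h^\perp$. Since $\int|h_N''|^2=CL^{-3}$, the same decomposition shows that

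$$
\limsup\beta^{-1}\int|\nabla U|^2\le C\eta^2\quad\text{outside the normal collar over }K_W.\tag{8.3}
$$

### 8.2 The relative energy estimate

Let $v=u_h-U$. Since $\Phi$ is constant on contours, $\int\Phi U_2=0$. Hence $\int f\cdot U=\int\Psi U_2=\int BU_2$. Using (7.2), (7.5) and $E(0)=o(\beta)$, we obtain

$$
\int_0^Ta(v,v)\le o(\beta)+\int_0^T\Big(\beta\int Bv_2-a(U,v)-\mathcal N_\Phi(u_h,u_h)\Big).
$$

Expand $\mathcal N_\Phi(u_h,u_h)=\mathcal N_\Phi(u_h,U)+\mathcal N_\Phi(U,v)+\mathcal N_\Phi(v,v)$. Since $U^\perp=-\nabla_h\Phi$,

$$
\mathcal N_\Phi(u_h,U)=-\tfrac12\int u_h\cdot\nabla_h|\nabla\Phi|^2,\qquad\mathcal N_\Phi(U,v)=-\int\big(\Delta\Phi\,\nabla_h\Phi+\tfrac12\nabla_h|\nabla\Phi|^2\big)\cdot v .
$$

After integration in time, the gradient terms tend to zero by (7.1). Therefore

$$
\int_0^Ta(v,v)\le o(\beta)+\int_Q\mathbf r\cdot v-\int_0^T\mathcal N_\Phi(v,v).
$$

By (7.3) and (8.1), the last term is at most

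$$
C_\Omega c_0\nu\|\nabla v\|_Q^2+C_\eta\|v\|_Q\|\nabla v\|_Q .
$$

Choose $c_0$ so that $C_\Omega c_0\le\frac12$. The second term is $o(\beta)$ by Theorem 2(a), however large $C_\eta$ is. This is what allows $\Psi$ to approximate a discontinuous $\psi$. Now (7.7) and (8.2) give

$$
\limsup\beta^{-1/2}\|\nabla(u_h-U)\|_Q\le C\eta .\tag{8.4}
$$

### 8.3 Parts (b) and (c)

Over $K_W$, the rescaled field $\ell\,U(t,x+\ell sn)$ converges to $-Ak\,\mathfrak m'(ks)\,n_h^\perp$, together with its $s$-derivative. The squared $H^1_s$ norm of the rescaled $v$, integrated over $(0,T)\times K$, is at most $C\beta^{-1}\|\nabla v\|_Q^2$. Over $K\setminus K_W$, use (8.3) and step 2. Since $|A-\mathcal T|\le\eta$ on $K_W$, part (b) follows from (8.4) on letting $\eta\to0$.

For (c), note that $\int_0^\infty\mathfrak m''^2=-\int_0^\infty\mathfrak m'\mathfrak m=\frac12$. Over $K_W$, the normalized dissipation of $U$ therefore converges to

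$$
\tfrac12\nu_n|n_h|^2k^3A^2\,dS\,dt=\tfrac12A^2n_1\,dS\,dt .
$$

Together with (8.3) and (8.4), this proves (c).

### 8.4 Part (a)

Let $g$ be a smooth horizontal test field on $(0,T)\times\mathbb R^3$. Write $g=\Psi'e_2+\nabla_h\pi'$ as in (6.1). Put $\Phi'=\Psi'\,(1-h_0(d_*/\ell))$ and $W=\nabla_h^\perp\Phi'$. Then

$$
|\nabla\Phi'|\le C/d,\qquad\|\nabla W\|_Q+\beta\|d\,(\Psi'-\Phi')\|_Q\le C\beta^{1/2}.
$$

Integration by parts gives

$$
\int(f\cdot W+\Phi'U_2)=\int BW_2,\qquad\mathcal N_{\Phi'}(U,U)=\int\Delta\Phi\,\nabla_h\Phi\cdot W .
$$

Hence $\mathcal R_{\Phi'}(U)=\int\mathbf r\cdot W$. Subtract this identity from (7.5):

$$
\beta\int_Q\Phi'v_2=\int_0^T\Big(a(v,W)-\mathcal N_{\Phi'}(v,u_h)-\mathcal N_{\Phi'}(U,v)\Big)-\int_Q\mathbf r\cdot W+o(\beta).
$$

By (7.3), (7.7), (8.2) and (8.4), the right side is at most $C\eta\beta+o(\beta)$ in absolute value. Hardy's inequality and (8.4) also give $\limsup|\int_Q(\Psi'-\Phi')v_2|\le C\eta$. With (7.1), we conclude that

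$$
\limsup\Big|\int_Qg\cdot(u_h-U)\Big|\le C\eta .
$$

Finally,

$$
\int_Qg\cdot U=\int_Q\Psi'\partial_1\Phi\ \longrightarrow\ -\int_Q\Psi\,\partial_1\Psi'-\int_\Sigma c_j\Psi'n_1 .
$$

By step 3, this limit is within $C\eta$ of

$$
-\int_0^T\!\!\int_{\mathbb R^3}\psi\operatorname{curl}g=\langle\nabla_h^\perp\psi,g\rangle .
$$

Let $\eta\to0$. Since $u_3\to0$ by (1.3), this proves (a). ∎
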